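\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[authoryear,round]{natbib}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\Ep}{\mathrm{E}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\Gm}{\boldsymbol{\Gamma}}
\newcommand{\Gh}{\widehat{\boldsymbol{\Gamma}}}
\newcommand{\Dl}{\boldsymbol{\Delta}}
\newcommand{\Om}{\boldsymbol{\Omega}}
\newcommand{\Pj}{\boldsymbol{\Pi}}
\newcommand{\Dm}{\boldsymbol{D}}
\newcommand{\Em}{\boldsymbol{E}}
\newcommand{\Hm}{\boldsymbol{H}}
\newcommand{\Zm}{\boldsymbol{Z}}
\newcommand{\Wm}{\boldsymbol{W}}
\newcommand{\Id}{\boldsymbol{I}}
\newcommand{\one}{\boldsymbol{1}}
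\newcommand{\Rad}{\boldsymbol{\varepsilon}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\argmin}{\operatorname*{argmin}}
\newcommand{\step}[1]{\medskip\noindent\#\ \underline{#1}}
\newcommand{\pf}[1]{\bigskip\noindent\textbf{Proof of #1:}}
\newcommand{\done}{\hfill$\square$}

\title{Optimal Rates for Average Effects in Nonseparable Panel Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how accurately average effects can be estimated in a nonseparable panel model with unobserved individual and time effects, when no model for the treatment assignment is available. \citet{ffw21} proved that a matrix-completion estimator is consistent if the conditional mean function has summable singular values. We show that, under the same assumptions, a reweighting of its residuals reduces the error to $o_P(n^{-1/2})$, where $n$ is the smaller panel dimension, and yields valid confidence intervals. Consistency requires no smoothness. Under an overlap condition we then find the minimax rate, with no logarithmic gap, for every square-summable sequence of bounds on the singular values and every pair of panel dimensions. For bounded outcomes and singular values of order $j^{-\alpha}$, $\alpha>1$, this rate is $n^{-1+1/(2\alpha)}$. The estimator that attains it uses no information on the singular values.

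\medskip\noindent\textbf{Keywords:} Nonseparable Panel, Matrix Completion, Balancing Weights, Minimax Rate, Two-Way Heterogeneity
\end{abstract}

\section{Introduction}

Panel data make it possible to estimate the effect of a treatment whose assignment depends on unobserved characteristics of units and periods. If these characteristics enter the outcome in an unknown nonlinear way, the matrix of mean potential outcomes has full rank, and only the decay of its singular values links the observed cells to the missing ones. In this paper we ask what that decay implies for the precision with which average effects can be estimated.

Our starting point is \citet{ffw21}, hereafter FFW. They estimate the average structural function (ASF) by nuclear norm regularized matrix completion, as in \citet{athey21}. Their main theorem states that this estimator is consistent when the singular values $s_j$ of the conditional mean function are summable, the dimensions $N$ and $T$ grow at the same rate, and the assignment satisfies a spectral norm condition and some further moment conditions. With $n=\min(N,T)$, the error bound in their proof is of larger order than $n^{-1/4}$. They obtain faster rates for a matching estimator, but only under additional high-level conditions on the estimated factors and the matching weights.

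We add to the matrix-completion estimator a weighted average of its residuals, with weights that are as close as possible in spectral norm to the matrix of ones. Our first result is that the error of the corrected estimator is $o_P(n^{-1/2})$ under a subset of the assumptions of FFW. This is small enough for inference on the population ASF with two-way clustered standard errors. If the summability condition is dropped, both the original and the corrected estimator remain consistent. None of this restricts the ratio $N/T$.

Our main result gives the best possible rate. If outcomes are bounded and the assignment satisfies an overlap condition, then the minimax risk over all models with singular values at most $s_1=1\geq s_2\geq\cdots$ is, up to constants,
\begin{equation}\label{eq:intro}
\frac1{\sqrt n}\sum_{j=1}^n\min\Big\{s_j,\frac1{\sqrt n}\Big\}+\min\Big\{1,\Big(\sum_{j>n}s_j^2\Big)^{1/2}\Big\}.
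\end{equation}
This holds for all $N$ and $T$ and every square-summable sequence, and there is an analogous formula for unbounded outcomes. The lower bound comes from two mixtures of noiseless models that have different ASFs but exactly the same distribution of the data. When the propensity score is required to be a fixed function of the unit's and the period's own effects, we show that \eqref{eq:intro} is still the minimax rate up to a factor $(\log n)^2$.

The form of the estimator is not new. It is an augmented linear estimator in the sense of \citet{hw21}. \citet{awz22} used weights of small spectral norm to estimate a regression coefficient at rate $1/n$ in a complete panel with a bounded number of possibly weak factors. \citet{wang21} introduced spectral balancing weights for matrix completion, in order to reweight the least squares loss. \citet{alex26} adapts the estimator of \citet{awz22} to the average effect on the treated, and takes a bound on the nuclear norm of the imputation error as an assumption. Our contribution is to derive such bounds in the infinite-rank model, and to prove that the resulting rates cannot be improved.

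Other recent work on this model uses more structure. \citet{chlz23} and \citet{ckl24} obtain normal approximations under conditions on the eigenvalues and the sieve basis, the latter with observation probabilities that vary only across units. \citet{abadie24} construct a doubly robust estimator from latent factor models for both the outcomes and the assignment probabilities. \citet{feng20} and \citet{dhz26} combine estimates of smooth outcome and propensity functions that are obtained from proxies or from a long pre-treatment history. \citet{ai25} prove consistency for smooth structural functions. Our upper bounds need no eigenvalue gaps, no incoherence, and no smoothness or low rank of the propensity scores. We know of no earlier minimax rate for average effects in this model. On the other hand, our conditions exclude staggered adoption designs with a large treated block, which \citet{dhz26} allow. The main theorem of FFW excludes them as well, see Remark~\ref{rem:stag}.

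Section~\ref{sec:model} sets out the model. Section~\ref{sec:est} defines the estimator and studies it under the assumptions of FFW. Section~\ref{sec:opt} contains the minimax results, and Section~\ref{sec:ex} evaluates the rate in examples. Proofs are in the Appendix.

\section{Model and Target Parameters}\label{sec:model}

The model of FFW is
\[
Y_{it}=g(X_{it},A_i,B_t,U_{it}),\qquad i=1,\ldots,N,\quad t=1,\ldots,T,
\]
where the outcome $Y_{it}$ and the discrete treatment $X_{it}$ are observed, while the function $g$, the effects $A_i$ and $B_t$, and the error $U_{it}$ are not. We write $X^{NT}$, $A^N$ and $B^T$ for the collections of these variables in the sample. Fix a treatment level $x$, which we suppress from now on, and let $D_{it}=\ind\{X_{it}=x\}$. Under the homogeneity, exogeneity and rank similarity conditions of FFW, the potential outcome at $x$ has conditional mean $m(A_i,B_t)$ for some function $m$. We only use the following consequences of their assumptions.

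\begin{assumption}[Model]\label{ass:model}
(a) The $A_i$ are i.i.d.\ with distribution $F_A$, the $B_t$ are i.i.d.\ with distribution $F_B$, and $A^N$ is independent of $B^T$. (b) The function $m$ belongs to $L_2(F_A\times F_B)$. (c) Conditional on $(X^{NT},A^N,B^T)$, the errors $E_{it}:=D_{it}\{Y_{it}-m(A_i,B_t)\}$ are independent, with mean zero and fourth moments bounded by a constant.
\end{assumption}

Let $\Gm$ be the $N\times T$ matrix with entries $\Gamma_{it}=m(A_i,B_t)$. The targets are the ASF of FFW and its population version,
\[
\mu=\frac1{NT}\sum_{i=1}^N\sum_{t=1}^T\Gamma_{it},\qquad \theta=\Ep\,m(A_i,B_t).
\]
Average treatment effects are differences of these across treatment levels. Distribution functions of potential outcomes are covered by taking $\ind\{Y_{it}\leq y\}$ as the outcome.

Every square-integrable $m$ has a singular value decomposition
\[
m(a,b)=\sum_{j\geq1}s_j\,u_j(a)\,v_j(b),\qquad s_1\geq s_2\geq\cdots\geq0,
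\]
with orthonormal $u_j\in L_2(F_A)$ and $v_j\in L_2(F_B)$, and with $\sum_js_j^2=\|m\|_{L_2}^2$. We write $s=s(m)$ for the sequence of singular values and $\tau_R=\tau_R(s)=(\sum_{j>R}s_j^2)^{1/2}$. The smoothness assumption of FFW is
\begin{equation}\label{eq:sum}
\sum_{j\geq1}s_j<\infty .
\end{equation}
We impose it only where stated. With $n=\min(N,T)$ and $M\in[1,\infty]$, define
\begin{equation}\label{eq:rate}
r_n(s,M)=\frac1n\sum_{j=1}^n\min\{\sqrt n\,s_j,\,M\}+\min\{\tau_n(s),\,M\}.
\end{equation}
The constant $M$ will be a bound on $|m|$, and \eqref{eq:intro} is the case $M=1$. The function $r_n$ is nondecreasing in each $s_j$. It tends to zero for every square-summable $s$, because $n^{-1/2}\sum_{j\leq n}s_j\leq n^{-1/2}\sum_{j\leq R}s_j+\tau_R$ for every $R$.

We also set $L=\max(N,T)$, so that $nL=NT$. For $N\times T$ matrices, $\|\cdot\|_\infty$, $\|\cdot\|_2$ and $\|\cdot\|_1$ are the spectral, Frobenius and nuclear norms, $\ip{\cdot}{\cdot}$ is the trace inner product, and $\circ$ is the entrywise product. The matrices $\Dm$ and $\Em$ have entries $D_{it}$ and $E_{it}$, and $\one$ is the matrix of ones. In asymptotic statements $m$, $F_A$ and $F_B$ are fixed.

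\section{Estimation via Spectral Balancing}\label{sec:est}

\subsection{The estimator}

For a penalty $\rho>0$ and a bound $M\in[1,\infty]$, let
\begin{equation}\label{eq:mc}
\Gh\in\argmin_{\Zm:\ \max_{i,t}|Z_{it}|\leq M}\ \frac12\sum_{i,t}D_{it}(Y_{it}-Z_{it})^2+\rho\|\Zm\|_1 .
\end{equation}
The estimator of FFW takes $M=\infty$ and is $\widehat\mu=(NT)^{-1}\sum_{i,t}\{D_{it}Y_{it}+(1-D_{it})\widehat\Gamma_{it}\}$. To correct it we compute weights
\begin{equation}\label{eq:w}
\Om\in\argmin\big\{\|\Wm-\one\|_\infty:\ W_{it}=0\text{ whenever }D_{it}=0\big\},
\end{equation}
where ties are broken by a rule that depends only on $\Dm$. This program is convex and has no tuning parameter. Our estimator is
\begin{equation}\label{eq:est}
\widetilde\mu=\frac1{NT}\sum_{i,t}\widetilde Y_{it},\qquad \widetilde Y_{it}=\widehat\Gamma_{it}+\Omega_{it}(Y_{it}-\widehat\Gamma_{it}).
\end{equation}
Let $\Hm=\Om-\one$ be the remaining imbalance and $\Dl=\Gh-\Gm$ the imputation error. Then
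\begin{equation}\label{eq:dec}
\widetilde Y_{it}-\Gamma_{it}=\Omega_{it}E_{it}-H_{it}\Delta_{it},\qquad
|\widetilde\mu-\mu|\leq\frac{|\ip{\Om}{\Em}|}{NT}+\frac{\|\Hm\|_\infty\|\Dl\|_1}{NT}.
\end{equation}
The first term in the bound is noise. The second is a product in which $\Gh$ enters only through its nuclear norm error.

\subsection{Convergence rate of the corrected estimator}

The only restriction that we need on the assignment concerns an observable quantity.

\begin{assumption}[Balance]\label{ass:bal}
$\|\Hm\|_\infty=O_P(\sqrt L)$.
\end{assumption}

FFW define $P_{it}=\Pr(D_{it}=1\mid A^N,B^T)$ and assume that the matrix with entries $D_{it}/P_{it}-1$ has spectral norm $O_P(\sqrt{N+T})$. The weights $D_{it}/P_{it}$ are feasible in \eqref{eq:w}, so their condition implies Assumption~\ref{ass:bal}.

\begin{theorem}\label{th:main}
Let Assumptions~\ref{ass:model} and \ref{ass:bal} hold. Let $N,T\to\infty$ at arbitrary relative rates, and take $M=\infty$, $\rho/\sqrt L\to\infty$ and $\rho/\sqrt{NT}\to0$.
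\begin{enumerate}[(a)]
\item Both estimators are consistent. More precisely, $\widehat\mu-\mu=o_P(1)$ and
\[
\widetilde\mu-\mu=O_P\big(r_n(s,\infty)+(NT)^{-1/2}\big).
\]
\item If \eqref{eq:sum} holds, then $\|\Gh-\Gm\|_1=o_P(\sqrt{NT})$ and
\[
\widetilde\mu-\mu=o_P(n^{-1/2}).
\]
\end{enumerate}
\end{theorem}

The conditions on $\rho$ are those of FFW. Part (a) therefore contains their main theorem, without the smoothness assumption, the condition on $N/T$, or the three conditions on averages involving $P_{it}^{-1}$. Part (b) uses no assumption beyond theirs, and does not rely on restricted strong convexity. Its proof shows that $\Gh$ recovers the averages of $\Gm$ over large blocks, and that its nuclear norm is asymptotically no larger than that of $\Gm$. These two facts together force convergence in nuclear norm.

\begin{remark}[Other effects]
Let $\widetilde\mu_t$ and $\mu_t$ be the averages over $i$ of $\widetilde Y_{it}$ and $\Gamma_{it}$. Changing the signs of columns does not affect $\|\Hm\|_\infty$, so $\sum_t|\sum_iH_{it}\Delta_{it}|\leq\|\Hm\|_\infty\|\Dl\|_1$. Our upper bounds for $|\widetilde\mu-\mu|$ hence also apply to $T^{-1}\sum_t|\widetilde\mu_t-\mu_t|$, after adding a noise term of order $N^{-1/2}$. For effects on the treated, note that $\sum_{i,t}(1-D_{it})\Gamma_{it}=NT\mu-\sum_{i,t}D_{it}Y_{it}+\ip{\Dm}{\Em}$. The average of $\Gamma_{it}$ over the cells with $D_{it}=0$ can thus be estimated at the same rate as $\mu$, provided that the share of these cells stays away from zero.
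\end{remark}

\begin{remark}[Staggered adoption]\label{rem:stag}
If $\Dm$ vanishes on an $N_1\times T_1$ block, then $\|\Hm\|_\infty\geq\sqrt{N_1T_1}$. Assumption~\ref{ass:bal}, and with it the spectral condition of FFW, therefore fails when a fixed share of the units stays in another treatment state throughout a fixed share of the periods.
\end{remark}

\subsection{Inference}

Let $\sigma_A^2$ and $\sigma_B^2$ be the variances of $\Ep[\Gamma_{it}\mid A_i]$ and $\Ep[\Gamma_{it}\mid B_t]$. With $\widetilde Y_{i\cdot}$ and $\widetilde Y_{\cdot t}$ denoting the row and column means of the $\widetilde Y_{it}$, define
\[
V=\frac{\sigma_A^2}N+\frac{\sigma_B^2}T,\qquad
\widehat V=\frac1{N^2}\sum_{i=1}^N(\widetilde Y_{i\cdot}-\widetilde\mu)^2+\frac1{T^2}\sum_{t=1}^T(\widetilde Y_{\cdot t}-\widetilde\mu)^2 .
\]

\begin{theorem}\label{th:clt}
Under the conditions of Theorem~\ref{th:main}(b), if $\liminf nV>0$, then $\widehat V/V\to1$ in probability and $(\widetilde\mu-\theta)/\widehat V^{1/2}\to\mathcal N(0,1)$ in distribution.
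\end{theorem}

The variance $V$ is the usual one for a two-way clustered mean \citep{menzel21}. To first order, $\widetilde\mu$ is as precise as the infeasible average of all $NT$ potential outcomes.

\section{Optimal Rates}\label{sec:opt}

\subsection{A finite-sample upper bound}

To benefit from faster decay of the singular values we use the following conditions.

\begin{assumption}[Bounds and overlap]\label{ass:ov}
(a) $|m|\leq M$ for a known $M\in[1,\infty]$. (b) $\Ep[\exp(E_{it}^2)\mid X^{NT},A^N,B^T]\leq3$. (c) There are a constant $\pi>0$ and a fixed ordering of the cells $(i,t)$ such that $D_{it}=1$ has probability at least $\pi$, conditional on $A^N$, $B^T$ and the values of $D$ in all earlier cells.
\end{assumption}

Parts (a) and (b) hold with $M=1$ for outcomes in $[0,1]$. Part (c) holds if the $D_{it}$ are conditionally independent with arbitrary $P_{it}\geq\pi$. It also allows for state dependence and for interactions between the assignments of different units.

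\begin{theorem}\label{th:up}
There are absolute constants $c_\rho$ and $C$ with the following property. Let Assumptions~\ref{ass:model} and \ref{ass:ov} hold, and take $\rho=c_\rho M\sqrt L$, with $\Gh=0$ if $M=\infty$. Then, for all $N$ and $T$,
\[
\Ep|\widetilde\mu-\mu|\leq C\pi^{-2}\big\{r_n(s(m),M)+(NT)^{-1/2}\big\}.
\]
\end{theorem}

The estimator does not depend on $s(m)$ or on $\pi$. We have not tried to optimize the power of $\pi$.

\subsection{Lower bounds}

Fix a square-summable sequence $\bar s$ with $1=\bar s_1\geq\bar s_2\geq\cdots\geq0$. Let $\mathcal P(\bar s,M)$ be the set of data generating processes that satisfy Assumptions~\ref{ass:model} and \ref{ass:ov} with $\pi=1/4$, and for which $s_j(m)\leq\bar s_j$ for all $j$. Put $\kappa=\min\{M,(\sum_j\bar s_j^2)^{1/2}\}$. This constant does not depend on $N$ and $T$, and it equals one if $M=1$.

\begin{theorem}\label{th:low}
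There are absolute constants $c,C>0$ such that, for all $N$, $T$, $\bar s$ and $M$,
\[
\frac c\kappa\,r_n(\bar s,M)\ \leq\ \inf_{\check\mu}\ \sup_{\mathcal P(\bar s,M)}\Ep|\check\mu-\mu|\ \leq\ C\,r_n(\bar s,M),
\]
where the infimum is over all estimators. The upper bound is attained by $\widetilde\mu$. The lower bound also holds with $\theta$ in place of $\mu$. It remains valid if we require that $m$ has finite rank, $E_{it}=0$, and the $D_{it}$ are independent given $(A^N,B^T)$ with $P_{it}\in[1/4,3/4]$.
\end{theorem}

The processes in the last sentence of the theorem lie within the model of FFW. The lower bound is driven by rare types of units. A type with probability of order $1/n$ contributes a singular value of order $n^{-1/2}$, however irregular its outcomes are over time. If the type appears once in the sample, then a high mean outcome cannot be told apart from selection into the periods with high outcomes. The difficulty is that some types appear $k\geq2$ times. Overlap then limits the hidden bias to be exponentially small in $k$, and an estimator could extrapolate from these types to the others. We prevent this by mixing types of two different frequencies, so that the bias to be hidden is itself exponentially small in $k$.

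This construction lets $P_{it}$ depend on the effects of other units, as FFW do. Much of the literature assumes instead that $P_{it}=p(A_i,B_t)$. The next theorem shows that this restriction changes the rate by at most a logarithmic factor.

\begin{theorem}\label{th:graphon}
Let $\mathcal P_0(\bar s,M)$ consist of the processes in $\mathcal P(\bar s,M)$ for which the $D_{it}$ are independent given $(A^N,B^T)$, with $P_{it}=p(A_i,B_t)\in[1/4,3/4]$ for some function $p$. There is an absolute constant $c>0$ such that, for all $n\geq2$,
\[
\inf_{\check\mu}\ \sup_{\mathcal P_0(\bar s,M)}\Ep|\check\mu-\mu|\ \geq\ \frac{c\,r_n(\bar s,M)}{\kappa(\log n)^2}.
\]
The same holds with $\theta$ in place of $\mu$.
\end{theorem}

We do not know whether a logarithmic improvement over $r_n$ is actually possible on $\mathcal P_0(\bar s,M)$.

\section{Examples}\label{sec:ex}

\begin{example}[Factor model]
Let $M=1$ and suppose that $m$ has rank at most $R\leq n$, with no condition on the strength of the factors. The minimax rate is $R/n$. In particular, without further restrictions the rate $(NT)^{-1/2}$ is unattainable if $N/T$ tends to zero or infinity, even with a single factor.
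\end{example}

\begin{example}[Polynomial decay]
For $\bar s_j=j^{-\alpha}$ and $M=1$,
\[
r_n(\bar s,1)\asymp
\begin{cases}
n^{-1+1/(2\alpha)}&\text{if }\alpha>1,\\
n^{-1/2}\log n&\text{if }\alpha=1,\\
n^{1/2-\alpha}&\text{if }1/2<\alpha<1.
\end{cases}
\]
Since $\Ep|\mu-\theta|=O(n^{-1/2})$, the population ASF can be estimated at rate $n^{-1/2}$ uniformly over this class if and only if $\alpha>1$.
\end{example}

\begin{example}[H\"older smoothness]
Let $A_i\in[0,1]^d$, and let $a\mapsto m(a,b)$ lie in a fixed H\"older ball of order $\beta$ for every $b$. Piecewise Taylor polynomials in $a$ give approximations of rank $R$ with error $O(R^{-\beta/d})$. Hence $s_{2R}\leq\tau_R/\sqrt R=O(R^{-1/2-\beta/d})$. If $\beta>d/2$, then \eqref{eq:sum} holds and Theorem~\ref{th:up} gives the rate $n^{-2\beta/(2\beta+d)}$. Our lower bounds concern classes defined by singular values, and we do not claim that this rate is optimal over H\"older balls.
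\end{example}

\begin{example}[Summable singular values]
For $M=\infty$, the sequence $\sqrt n\,r_n(\bar s,\infty)$ is bounded if and only if $\bar s$ is summable. The smoothness assumption of FFW is thus exactly the condition for uniform $\sqrt n$-consistency when $m$ is unbounded. For bounded $m$ it implies no specific rate beyond $o(n^{-1/2})$. To see this, take any positive $\epsilon_n\to0$, choose $n_1<n_2<\cdots$ with $\sum_k\epsilon_{n_k}\leq1$, and set $\bar s_j=\sum_k\epsilon_{n_k}n_k^{-1}\ind\{j\leq n_k\}$ for $j\geq2$. Then $\bar s$ is summable, and $r_n(\bar s,1)\geq\epsilon_nn^{-1/2}$ for every $n=n_k$.
\end{example}

\section*{Appendix A: Proofs of Results}
\renewcommand{\thesection}{A}
\setcounter{equation}{0}
\setcounter{lemma}{0}

We use repeatedly that $|\ip{\Wm}{\Zm}|\leq\|\Wm\|_\infty\|\Zm\|_1$, $\|\Zm\|_2\leq\sqrt n\|\Zm\|_\infty$ and $\|\Zm\|_2\leq\|\Zm\|_1\leq\sqrt n\|\Zm\|_2$. We write $|\cdot|$ for the Euclidean norm of a vector, and $C$ for absolute constants that may change from line to line. We need two published bounds for an $N\times T$ matrix $\Zm$ with independent mean-zero entries. If $\Ep Z_{it}^4\leq b$, then Theorem~2 of \citet{latala05} gives
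\begin{equation}\label{eq:lat}
\Ep\|\Zm\|_\infty\leq Cb^{1/4}\sqrt L .
\end{equation}
If $\Ep\exp(Z_{it}^2)\leq3$, then Theorem~4.4.5 of \citet{versh18} gives an absolute constant $C_0\geq1$ such that
\begin{equation}\label{eq:subg}
\Pr\big(\|\Zm\|_\infty>C_0(\sqrt L+u)\big)\leq2e^{-u^2}\qquad\text{for all }u>0 .
\end{equation}

Five lemmas are stated as they are needed, and proved at the end of the appendix. Let $\Gm^R$ be the matrix with entries $\sum_{j\leq R}s_ju_j(A_i)v_j(B_t)$, with $\Gm^0=0$.

\begin{lemma}\label{lem:tail}
For all $0\leq R\leq R'$ we have $\Ep\|\Gm-\Gm^R\|_2^2=NT\tau_R^2$, $\Ep\|\Gm^R\|_1\leq\sqrt{NT}\sum_{j\leq R}s_j$, and
\[
\Ep\|\Gm-\Gm^R\|_1\leq\sqrt{NT}\Big(\sum_{R<j\leq R'}s_j+\sqrt n\,\tau_{R'}\Big).
\]
Letting $R'\to\infty$ gives $\Ep\|\Gm-\Gm^R\|_1\leq\sqrt{NT}\sum_{j>R}s_j$.
\end{lemma}

The next lemma collects standard consequences of \eqref{eq:mc}. The argument for part (c) follows \citet{nw11}.

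\begin{lemma}\label{lem:basic}
Suppose that $\Gm$ is feasible in \eqref{eq:mc} and that $\rho\geq2\|\Em\|_\infty$.
\begin{enumerate}[(a)]
\item For every feasible $\Zm$, $\|\Dm\circ\Dl\|_2^2+\rho\|\Gh\|_1\leq\|\Zm-\Gm\|_2^2+3\rho\|\Zm\|_1$. In particular, $\|\Gh\|_1\leq3\|\Gm\|_1$ and $\|\Dl\|_1\leq4\|\Gm\|_1$.
\item $\|\Gh\|_1\leq(1+4\|\Em\|_\infty/\rho)\|\Gm\|_1$.
\item For every $R$, $\|\Dm\circ\Dl\|_2^2+\rho\|\Dl\|_1\leq4\rho\sqrt{2R}\,\|\Dl\|_2+4\rho\|\Gm-\Gm^R\|_1$.
\end{enumerate}
\end{lemma}

For trace class operators, weak convergence and convergence of the norms imply norm convergence \citep{arazy81}. We use a quantitative form of this fact, which is a variant of the gentle measurement lemma of \citet{winter99}.

\begin{lemma}\label{lem:pinch}
For every matrix $\Zm$ and all orthogonal projections $\Pj_A$ and $\Pj_B$ of conformable sizes,
\[
\|\Zm-\Pj_A\Zm\Pj_B\|_1\leq2\big\{\|\Zm\|_1\big(\|\Zm\|_1-\|\Pj_A\Zm\Pj_B\|_1\big)\big\}^{1/2}.
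\]
\end{lemma}

\pf{Theorem~\ref{th:main}}
By \eqref{eq:lat}, applied conditionally, $\|\Em\|_\infty=O_P(\sqrt L)=o_P(\rho)$. Hence Lemma~\ref{lem:basic} applies with probability approaching one. Assumption~\ref{ass:bal} gives
\begin{equation}\label{eq:omF}
\|\Om\|_2\leq\sqrt{NT}+\sqrt n\,\|\Hm\|_\infty=O_P(\sqrt{NT}).
\end{equation}
Since $\Om$ is a function of $\Dm$, the conditional Chebyshev inequality shows that $\ip{\Om}{\Em}$ and $\ip{\Dm}{\Em}$ are $O_P(\sqrt{NT})$. By \eqref{eq:dec},
\begin{equation}\label{eq:dec2}
|\widetilde\mu-\mu|\leq O_P\big((NT)^{-1/2}\big)+O_P(n^{-1/2})\,\frac{\|\Dl\|_1}{\sqrt{NT}} .
\end{equation}

\step{Part (a):}
Lemma~\ref{lem:basic}(a) and Lemma~\ref{lem:tail}, with $R=0$ and $R'=n$, give $\|\Dl\|_1=O_P(\sqrt{nNT}\,r_n(s,\infty))$. The bound for $\widetilde\mu$ follows from \eqref{eq:dec2}. Next take $\Zm=\Gm^R$ in Lemma~\ref{lem:basic}(a). For fixed $R$ we get $\|\Dm\circ\Dl\|_2^2\leq\|\Gm-\Gm^R\|_2^2+o_P(NT)$, and the first term has mean $NT\tau_R^2$. Since $R$ is arbitrary,
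\begin{equation}\label{eq:obs}
\|\Dm\circ\Dl\|_2=o_P(\sqrt{NT}).
\end{equation}
Finally, $NT(\widetilde\mu-\widehat\mu)=\ip{\Om-\Dm}{\Em-\Dm\circ\Dl}$, which is $o_P(NT)$ by \eqref{eq:omF} and \eqref{eq:obs}. Thus $\widehat\mu$ is consistent too.

\step{Part (b):}
Now $\Ep\|\Gm\|_1\leq\sqrt{NT}\sum_js_j$, so $\|\Dl\|_1=O_P(\sqrt{NT})$. Let $a\in\{0,1\}^N$ and $b\in\{0,1\}^T$ be arbitrary, and put $\Dl_{ab}=\diag(a)\Dl\diag(b)$, where $\operatorname{diag}(a)$ is the diagonal matrix with diagonal $a$. Because $\one=\Om-\Hm$ and $\Om$ vanishes where $\Dm$ does,
\begin{equation}\label{eq:cut}
|a'\Dl b|=|\ip{\Om-\Hm}{\Dl_{ab}}|\leq\|\Om\|_2\|\Dm\circ\Dl\|_2+\|\Hm\|_\infty\|\Dl\|_1=o_P(NT),
\end{equation}
uniformly in $a$ and $b$.

Fix $\epsilon>0$. Choose $R$ with $\sum_{j>R}s_j\leq\epsilon/2$, and approximate $u_j$ and $v_j$, $j\leq R$, in $L_2$ by functions $\bar u_j$ and $\bar v_j$ that take finitely many values. Let $\bar\Gm$ have entries $\sum_{j\leq R}s_j\bar u_j(A_i)\bar v_j(B_t)$. Replacing $u_j,v_j$ by $\bar u_j,\bar v_j$ changes the $j$th term by a matrix with expected nuclear norm at most $\sqrt{NT}s_j(\|u_j-\bar u_j\|_{L_2}+\|\bar u_j\|_{L_2}\|v_j-\bar v_j\|_{L_2})$. We can therefore arrange that $e:=\|\Gm-\bar\Gm\|_1/\sqrt{NT}$ has mean at most $\epsilon$ for all $N$ and $T$.

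Up to null sets, partition the supports of $A_i$ and $B_t$ into finitely many sets of positive probability on which all the $\bar u_j$ and $\bar v_j$ are constant. Let $a_k\in\{0,1\}^N$ and $b_l\in\{0,1\}^T$ indicate the units and periods in these sets, and let $\Pj_A$ and $\Pj_B$ project onto their spans. Then $\Pj_A\bar\Gm\Pj_B=\bar\Gm$. Moreover, $|a_k|^2/N$ and $|b_l|^2/T$ converge in probability to positive limits, so \eqref{eq:cut} gives
\[
\|\Pj_A\Dl\Pj_B\|_1\leq\sum_{k,l}\frac{|a_k'\Dl b_l|}{|a_k||b_l|}=o_P(\sqrt{NT}).
\]
It follows that $\|\Pj_A\Gh\Pj_B-\bar\Gm\|_1\leq\sqrt{NT}\{e+o_P(1)\}$. By Lemma~\ref{lem:basic}(b), we also have $\|\Gh\|_1\leq\|\bar\Gm\|_1+\sqrt{NT}\{e+o_P(1)\}$. Therefore
\[
\|\Gh\|_1-\|\Pj_A\Gh\Pj_B\|_1\leq\sqrt{NT}\{2e+o_P(1)\}.
\]
We apply Lemma~\ref{lem:pinch} to $\Gh$ and use the triangle inequality through $\Pj_A\Gh\Pj_B$ and $\bar\Gm$ to find
\[
\frac{\|\Dl\|_1}{\sqrt{NT}}\leq2\Big[\frac{3\|\Gm\|_1}{\sqrt{NT}}\{2e+o_P(1)\}\Big]^{1/2}+2e+o_P(1).
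\]
Here $\|\Gm\|_1/\sqrt{NT}$ is $O_P(1)$ and does not depend on $\epsilon$, while $\Ep e\leq\epsilon$. Since $\epsilon$ is arbitrary, Markov's inequality gives $\|\Dl\|_1=o_P(\sqrt{NT})$. The claim follows from \eqref{eq:dec2} and $(NT)^{-1/2}=o(n^{-1/2})$.
\done

\pf{Theorem~\ref{th:clt}}
Let $m_A(A_i)=\Ep[\Gamma_{it}\mid A_i]-\theta$ and $m_B(B_t)=\Ep[\Gamma_{it}\mid B_t]-\theta$. The variables $\Gamma_{it}-\theta-m_A(A_i)-m_B(B_t)$ are uncorrelated with mean zero, so their average is $O_P((NT)^{-1/2})$. By Theorem~\ref{th:main}(b),
\[
\widetilde\mu-\theta=\frac1N\sum_im_A(A_i)+\frac1T\sum_tm_B(B_t)+o_P(n^{-1/2}).
\]
The two averages are independent and each obeys the central limit theorem. Passing to subsequences along which $n/N$ and $n/T$ converge, we obtain $(\widetilde\mu-\theta)/V^{1/2}\to\mathcal N(0,1)$.

It remains to show that $n(\widehat V-V)=o_P(1)$. By \eqref{eq:dec},
\[
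\widetilde Y_{i\cdot}-\theta-m_A(A_i)=\frac1T\sum_t\Omega_{it}E_{it}-\frac1T\sum_tH_{it}\Delta_{it}+\frac1T\sum_t\{\Gamma_{it}-\theta-m_A(A_i)\}.
\]
Consider the sum over $i$ of the square of each term on the right. For the first term it is $O_P(\|\Om\|_2^2/T^2)=O_P(N/T)$. For the third it has mean at most $\|m\|_{L_2}^2N/T$. Every row of $\Hm$ has length at most $\|\Hm\|_\infty$, so for the second it is at most $\|\Hm\|_\infty^2\|\Dl\|_2^2/T^2=o_P(LN/T)$. After multiplication by $n/N^2$, all three are $o_P(1)$. Centering is a contraction in the Euclidean norm, and so the triangle inequality and the law of large numbers give
\[
\Big\{\frac n{N^2}\sum_i(\widetilde Y_{i\cdot}-\widetilde\mu)^2\Big\}^{1/2}=\Big(\frac nN\Big)^{1/2}\sigma_A+o_P(1).
\]
The same argument applies to the columns.
\done

\bigskip
The next lemma is a restricted strong convexity bound. It is obtained by symmetrization and contraction as in \citet{klopp14}.

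\begin{lemma}\label{lem:rsc}
Let $M<\infty$, $\rho\geq16C_0M\sqrt L$, and let $D_{it}^*$ be i.i.d.\ Bernoulli$(\pi)$. Then
\[
S:=\sup_{\Zm:\ \max_{i,t}|Z_{it}|\leq2M}\Big\{\sum_{i,t}(\pi-D_{it}^*)Z_{it}^2-\frac\rho2\|\Zm\|_1\Big\}
\]
satisfies $S\geq0$ and $\Ep S\leq CM^2$.
\end{lemma}

\pf{Theorem~\ref{th:up}}
Take $c_\rho=16C_0$. We write $r_n=r_n(s(m),M)$. Since $\tau_n\leq\|m\|_{L_2}\leq M$, the last term of $r_n$ equals $\tau_n$.

\step{Reduction to an independent pattern:}
We treat $\Dm$ as an i.i.d.\ pattern with cells added, as in the semi-random model of \citet{cg18}. Let $p_{it}\geq\pi$ be the conditional probability in Assumption~\ref{ass:ov}(c), and let $V_{it}$ be uniform variables on $[0,1]$ that are independent of each other and of everything else. Put $D_{it}^*=D_{it}\ind\{V_{it}\leq\pi/p_{it}\}$. Given $(A^N,B^T)$ and all earlier values of $D$ and $V$, the variable $D_{it}^*$ is Bernoulli$(\pi)$. Hence the $D_{it}^*$ are i.i.d.\ and independent of $(A^N,B^T)$, and $D_{it}^*\leq D_{it}$.

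The matrix $\Dm^*/\pi$ is feasible in \eqref{eq:w}, so $\|\Hm\|_\infty\leq\|\Dm^*-\pi\one\|_\infty/\pi$. By \eqref{eq:subg}, $\Ep\|\Hm\|_\infty\leq C\sqrt L/\pi$, and the event
\[
\mathcal G=\big\{\|\Hm\|_\infty\leq2C_0\sqrt L/\pi,\ \|\Em\|_\infty\leq2C_0\sqrt L\big\}
\]
satisfies $\Pr(\mathcal G^c\mid A^N,B^T)\leq4e^{-L}$. The noise term in \eqref{eq:dec} has mean at most $C\Ep\|\Om\|_2/(NT)\leq C\pi^{-1}(NT)^{-1/2}$, by the inequality in \eqref{eq:omF}.

\step{Bound on the bias on $\mathcal G$:}
Let $R$ be the number of $j\leq n$ with $\sqrt n\,s_j>M$. Suppose first that $R\geq1$, so that $M<\infty$. Since $|\Delta_{it}|\leq2M$ and $D_{it}^*\leq D_{it}$, we have $\pi\|\Dl\|_2^2\leq\|\Dm\circ\Dl\|_2^2+\rho\|\Dl\|_1/2+S$. On $\mathcal G$, Lemma~\ref{lem:basic}(c) then gives
\[
\frac\rho2\|\Dl\|_1\leq S+4\rho\sqrt{2R}\,\|\Dl\|_2-\pi\|\Dl\|_2^2+4\rho\|\Gm-\Gm^R\|_1\leq S+\frac{8\rho^2R}\pi+4\rho\|\Gm-\Gm^R\|_1 .
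\]
We have $\Ep S\leq C\rho^2R$ by Lemma~\ref{lem:rsc}. Using Lemma~\ref{lem:tail} with $R'=n$,
\[
\Ep\big[\|\Dl\|_1\ind_{\mathcal G}\big]\leq\frac C\pi\sqrt{nNT}\Big(\frac{MR}n+\frac1{\sqrt n}\sum_{R<j\leq n}s_j+\tau_n\Big)=\frac C\pi\sqrt{nNT}\,r_n .
\]
If $R=0$, the bound $C\pi^{-1}\sqrt{nNT}\,r_n$ follows directly from $\|\Dl\|_1\leq4\|\Gm\|_1$ and Lemma~\ref{lem:tail}. This includes the case $M=\infty$, in which $\Dl=-\Gm$. In all cases, $\Ep[\|\Hm\|_\infty\|\Dl\|_1\ind_{\mathcal G}]/(NT)\leq C\pi^{-2}r_n$.

\step{Bound on the bias on $\mathcal G^c$:}
We always have $\|\Hm\|_\infty\leq\sqrt{NT}$, because $\Wm=0$ is feasible. Comparing the objective in \eqref{eq:mc} at $\Gh$ and $\Gm$, and using $\rho\geq1$, gives $\|\Dl\|_1\leq2\|\Gm\|_1+\|\Em\|_2^2$. This is also true if $M=\infty$. Now $\Ep\|\Gm\|_1\leq\sqrt{nNT}\|m\|_{L_2}$ and $\Ep\|\Em\|_2^4\leq C(NT)^2$, so
\[
\frac{\Ep[\|\Hm\|_\infty\|\Dl\|_1\ind_{\mathcal G^c}]}{NT}\leq C\sqrt n\,e^{-L}\|m\|_{L_2}+C\sqrt{NT}e^{-L/2}\leq C\Big(\frac{\|m\|_{L_2}}n+\frac1{\sqrt{NT}}\Big).
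\]
Since $s_j\leq M$, we have $\|m\|_{L_2}\leq\sum_{j\leq n}s_j+\tau_n\leq nr_n$. Adding up the three bounds completes the proof.
\done

\bigskip
We turn to the lower bounds. The classes of processes are unchanged if units and periods are interchanged, so we may assume that $n=N$. Both proofs compare two mixtures of models, a method that \citet{robins09} applied to missing data problems with observed covariates. The models have the following form. The effect $A_i$ is a type in $\{0,1,\ldots,J\}$, and type $j\geq1$ has probability $q_j$. The effect $B_t$ contains independent variables $b_{t1},\ldots,b_{tJ}$ with $b_{tj}\sim\text{Bernoulli}(\eta_j)$. We set
\begin{equation}\label{eq:types}
m(0,B_t)=0,\qquad m(j,B_t)=\delta_jb_{tj}\quad(j\geq1),\qquad X_{it}\text{ binary},\qquad Y_{it}=D_{it}\,m(A_i,B_t).
\end{equation}
In this model $\Ep\mu=\theta=\sum_jq_j\delta_j\eta_j$. We write $k_j$ for the number of units of type $j$ in the sample.

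\begin{lemma}\label{lem:design}
There are $J\geq1$, numbers $0<w_j\leq1/n$ with $\sum_jw_j\leq1$, and numbers $0\leq\delta_j\leq\min\{M,\sqrt n\}$, such that the following hold.
\begin{enumerate}[(a)]
\item For all $q_j\leq w_j$ and $\eta_j\in[0,1]$, the function in \eqref{eq:types} satisfies $s_j(m)\leq\bar s_j$ for all $j$.
\item $d_n:=\sum_jw_j\delta_j\geq\max\{1/n,\ r_n(\bar s,M)/(5\kappa)\}$.
\end{enumerate}
\end{lemma}

\pf{Theorem~\ref{th:low}}
The upper bound follows from Theorem~\ref{th:up}, because $r_n$ is monotone and $r_n(\bar s,M)\geq1/n\geq(NT)^{-1/2}$. For the lower bound, take $w_j$ and $\delta_j$ from Lemma~\ref{lem:design}.

\step{The two priors:}
Independently across $j$, draw a fair coin $\xi_j\in\{0,1\}$ and a variable $z_j\in[0,1]$. Put
\[
q_j=\tfrac12\,4^{-\xi_j}w_j,\qquad\eta_j=\tfrac14+\tfrac12z_j .
\]
Under prior $0$, $z_j$ is uniform and independent of $\xi_j$. Under prior $1$, the distribution function of $z_j$ given $\xi_j$ is $z-\xi_jz(1-z)/2$, which has mean $1/2+\xi_j/12$. Writing $\Ep_h$ for the expectation under prior $h$, we find
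\begin{equation}\label{eq:gap}
\Ep_1\theta-\Ep_0\theta=\sum_j\delta_j\cdot\frac12\cdot\frac{w_j}8\cdot\frac1{24}=\frac{d_n}{384}.
\end{equation}
Under prior $0$, the $D_{it}$ are independent fair coins. We now construct the assignment under prior $1$.

\step{Transforming the parameters:}
Given $\xi$, the probability of $A^N$ is $(1-\sum_lq_l)^{k_0}\prod_{l\geq1}q_l^{k_l}$, and $\sum_lq_l\leq1/2$. Changing $\xi_j$ from $0$ to $1$ multiplies this probability by at most $4^{-k_j}(1+3w_j/4)^N\leq3\cdot4^{-k_j}$. Given $(\xi_l)_{l\neq j}$, the variables $z_1,\ldots,z_{j-1}$ are independent of $(\xi_j,A^N)$. Hence, under prior $1$,
\[
\varphi_j:=\Pr(\xi_j=1\mid A^N,z_1,\ldots,z_{j-1})\leq3\cdot4^{-k_j}.
\]
The distribution function of $z_j$ given $(A^N,z_1,\ldots,z_{j-1})$ is $z-\varphi_jz(1-z)/2$. Following \citet{rosen52}, define
\[
z_j^*=z_j-\tfrac12\varphi_jz_j(1-z_j),\qquad\eta_j^*=\tfrac14+\tfrac12z_j^* .
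\]
Then $z_j^*$ is uniform and independent of $(A^N,z_1,\ldots,z_{j-1})$. Therefore $z_1^*,\ldots,z_J^*$ are i.i.d.\ uniform and independent of $A^N$. The distribution of $A^N$ is the same under both priors, so
\begin{equation}\label{eq:same}
(A^N,\eta^*)\text{ under prior }1\text{ has the same distribution as }(A^N,\eta)\text{ under prior }0 .
\end{equation}
Moreover, $|\eta_j^*-\eta_j|\leq\frac3{16}4^{-k_j}$. For given values of the parameters, $\eta^*$ is a nonrandom function of $A^N$.

\step{Hiding the difference:}
Fix a period $t$ and a type $j\geq1$ with $k=k_j\geq1$. Define $\gamma_1$ and $\gamma_0$ by
\[
1-\gamma_1=\eta_j^*/\eta_j,\qquad1-\gamma_0=(1-\eta_j^*)/(1-\eta_j).
\]
Since $\eta_j\in[1/4,3/4]$, we have $|\gamma_b|\leq4^{-k}$. Given $b_{tj}=b$, draw signs $\zeta\in\{-1,1\}^k$, one for each unit of type $j$, with probabilities
\[
2^{-k}\Big\{1-\gamma_b+\gamma_b\prod_i(1-2\zeta_i)\Big\}.
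\]
These sum to one, and they are nonnegative because $|\gamma_b|(1+3^k)\leq1$. The draws are independent across types and periods. We generate them from an additional uniform component of $B_t$, on which $m$ does not depend, so they are functions of $(A^N,B_t)$. Set $P_{it}=1/2+\zeta_i/4$ for these units and $P_{it}=1/2$ for units of type $0$. Let the $D_{it}$ be conditionally independent with these probabilities. Every process in the support of either prior then belongs to $\mathcal P(\bar s,M)$ and satisfies the restrictions in the theorem.

The average of $(1-2\zeta_i)\Pr(D_{it}=d_i\mid\zeta_i)$ over $\zeta_i=\pm1$ equals $0$ for $d_i=1$ and $1$ for $d_i=0$. Given $b_{tj}=b$, the assignment vector $d\in\{0,1\}^k$ of the units of type $j$ therefore has probability
\[
(1-\gamma_b)2^{-k}+\gamma_b\ind\{d=0\}.
\]
For every $d\neq0$, the joint probability of $d$ and $b_{tj}=1$ is thus $\eta_j^*2^{-k}$, and that of $d$ and $b_{tj}=0$ is $(1-\eta_j^*)2^{-k}$. When $d=0$ the data contain no further information on $b_{tj}$. Consequently, given the parameters and $A^N$, the data have the distribution that they would have with success probabilities $\eta^*$ and assignment by fair coins. By \eqref{eq:same}, the data have the same distribution under the two priors.

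\step{Conclusion:}
Any estimator with finite maximal risk satisfies $\Ep_0\check\mu=\Ep_1\check\mu$. Since $\Ep_h\mu=\Ep_h\theta$, equation \eqref{eq:gap} gives
\[
\Ep_0|\check\mu-\mu|+\Ep_1|\check\mu-\mu|\geq|\Ep_1\mu-\Ep_0\mu|=d_n/384,
\]
and likewise for $\theta$. Lemma~\ref{lem:design}(b) completes the proof.
\done

\pf{Theorem~\ref{th:graphon}}
We use priors with matching moments, as in \citet{cailow11} and \citet{wuyang16}. Let $K\geq2$ be the smallest integer with $K!\geq128K^2n^{5/2}$, so that $K\leq C\log n$. Put $a_l=(-1)^l\binom{2K}{K+l}/\binom{2K}K$. The finite difference of order $2K$ annihilates polynomials of degree less than $2K$. Applying this to even powers of $l$ gives
\begin{equation}\label{eq:fd}
\sum_{l=1}^Ka_l=-\frac12,\qquad\sum_{l=1}^Ka_l\,l^{2d-2}=0\quad\text{for }2\leq d\leq K .
\end{equation}
Let $\bar a=\sum_{l=1}^K|a_l|l^{-2}\leq2$, and define probabilities $\nu_l=|a_l|l^{-2}/\bar a$ on $\{1,\ldots,K\}$.

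\step{The two priors:}
Take $w_j$ and $\delta_j$ from Lemma~\ref{lem:design}. Draw $l_1,\ldots,l_J$ independently from $\nu$, and set $q_j=w_jl_j^2/(4K^2)$. Under prior $h\in\{0,1\}$, let $e_j=\ind\{l_j\equiv h\bmod2\}$. If $e_j=1$, set $\eta_j=1/2$ and $p(j,B_t)=1/4+b_{tj}/2$. If $e_j=0$, set $\eta_j=3/4$ and $p(j,B_t)=1/2$. Also set $p(0,B_t)=1/2$. All these processes belong to $\mathcal P_0(\bar s,M)$, and by \eqref{eq:fd},
\begin{equation}\label{eq:gap2}
|\Ep_1\theta-\Ep_0\theta|=\frac{d_n}{16K^2}\Big|\sum_l(-1)^l\nu_ll^2\Big|=\frac{d_n}{32K^2\bar a}\geq\frac{d_n}{64K^2}.
\end{equation}

\step{Bound on the total variation distance:}
For a single unit of type $j$, the events $\{D_{it}=1,b_{tj}=1\}$ and $\{D_{it}=1,b_{tj}=0\}$ have probabilities $3/8$ and $1/8$, whatever the value of $e_j$. Hence the conditional distribution of the data given the parameters and $A^N$ depends only on
\[
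\mathcal S=\big(A^N,\ (e_j\ind\{k_j\geq2\})_{j\leq J}\big).
\]
It suffices to compare the two distributions of $\mathcal S$. We pass from prior $0$ to prior $1$ by changing the rule for $e_j$ for one type at a time. In step $j$, condition on $(l_{j'})_{j'\neq j}$, on the set of units whose type is neither $0$ nor $j$, and on the types of those units. This information is independent of $l_j$ and determines the other coordinates of $\mathcal S$ that involve $e$. Let $N'\leq N$ be the number of remaining units. Given $l_j=l$, the count $k_j$ is binomial with $N'$ trials and success probability $yl^2$, where
\[
y=\frac{w_j}{4K^2(1-\sum_{j'\neq j}q_{j'})}\leq\frac{w_j}{3K^2}.
\]
Given $k_j$, the units of type $j$ are a uniformly random subset of the remaining ones. The conditional total variation distance in step $j$ is therefore
\[
\sum_{k\geq2}\Big|\sum_l(-1)^l\nu_l\binom{N'}k(yl^2)^k(1-yl^2)^{N'-k}\Big|
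\leq\sum_{k\geq2}\sum_{d\geq k}\binom{N'}d\binom dk\Big|\sum_l(-1)^l\nu_l(yl^2)^d\Big| .
\]
By \eqref{eq:fd}, the terms with $d\leq K$ vanish. Since $2NyK^2\leq Nw_j\leq1$, the rest is at most
\[
\sum_{d>K}\frac{(2NyK^2)^d}{d!}\leq\frac{Nw_j}{K!}.
\]
Summing over $j$, the two distributions of the data are within total variation distance $n/K!$.

\step{Conclusion:}
Both $\mu$ and $\theta$ lie in $[0,\sqrt n]$, so we may assume that $\check\mu$ does too. Then
\[
|\Ep_1\check\mu-\Ep_0\check\mu|\leq\frac{n^{3/2}}{K!}\leq\frac1{128K^2n}\leq\frac{d_n}{128K^2}.
\]
Together with \eqref{eq:gap2}, this gives $\Ep_0|\check\mu-\mu|+\Ep_1|\check\mu-\mu|\geq d_n/(128K^2)$, and likewise for $\theta$.
\done

\pf{Lemma~\ref{lem:tail}}
The first identity follows from orthonormality. The matrix with entries $u_j(A_i)v_j(B_t)$ has nuclear norm $\{\sum_iu_j(A_i)^2\}^{1/2}\{\sum_tv_j(B_t)^2\}^{1/2}$, whose mean is at most $\sqrt{NT}$. We use this for the terms with $j\leq R'$, and bound the remainder by $\Ep\|\Gm-\Gm^{R'}\|_1\leq\sqrt n\,\Ep\|\Gm-\Gm^{R'}\|_2\leq\sqrt{nNT}\,\tau_{R'}$.
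\done

\pf{Lemma~\ref{lem:basic}}
The sum of squares in \eqref{eq:mc} equals $\|\Em\|_2^2-2\ip{\Em}{\Zm-\Gm}+\|\Dm\circ(\Zm-\Gm)\|_2^2$. By optimality of $\Gh$, every feasible $\Zm$ satisfies
\begin{equation}\label{eq:opt}
\tfrac12\|\Dm\circ\Dl\|_2^2+\rho\|\Gh\|_1\leq\tfrac12\|\Zm-\Gm\|_2^2+\rho\|\Zm\|_1+\|\Em\|_\infty\|\Gh-\Zm\|_1 .
\end{equation}
Bounding the last term by $\rho(\|\Gh\|_1+\|\Zm\|_1)/2$ gives (a). Taking $\Zm=\Gm$ in \eqref{eq:opt} and using $\|\Dl\|_1\leq4\|\Gm\|_1$ gives (b).

For (c), let $\Pj_A$ and $\Pj_B$ project onto the column and row spaces of $\Gm^R$. Put $\Dl_2=(\Id-\Pj_A)\Dl(\Id-\Pj_B)$ and $\Dl_1=\Dl-\Dl_2$. The matrix $\Dl_1$ has rank at most $2R$ and $\|\Dl_1\|_2\leq\|\Dl\|_2$, so $\|\Dl_1\|_1\leq\sqrt{2R}\|\Dl\|_2$. Also $\|\Gm^R+\Dl_2\|_1=\|\Gm^R\|_1+\|\Dl_2\|_1$. The triangle inequality then yields
\[
\|\Gh\|_1\geq\|\Gm\|_1+\|\Dl\|_1-2\|\Dl_1\|_1-2\|\Gm-\Gm^R\|_1 .
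\]
Substituting this into \eqref{eq:opt} with $\Zm=\Gm$ gives (c).
\done

\pf{Lemma~\ref{lem:pinch}}
Let $\Zm=\sum_k\sigma_ka_kb_k'$ be a singular value decomposition, and put $x_k=|(\Id-\Pj_A)a_k|$ and $y_k=|(\Id-\Pj_B)b_k|$. Then
\[
\|\Pj_A\Zm\Pj_B\|_1\leq\sum_k\sigma_k\{(1-x_k^2)(1-y_k^2)\}^{1/2}\leq\|\Zm\|_1-\tfrac12\sum_k\sigma_k(x_k^2+y_k^2).
\]
By the Cauchy--Schwarz inequality,
\[
\|\Zm-\Pj_A\Zm\Pj_B\|_1\leq\sum_k\sigma_k(x_k+y_k)\leq\Big\{2\|\Zm\|_1\sum_k\sigma_k(x_k^2+y_k^2)\Big\}^{1/2}.
\]
The two displays together give the lemma.
\done

\pf{Lemma~\ref{lem:rsc}}
Taking $\Zm=0$ shows that $S\geq0$. Let $\Dm^{**}$ be an independent copy of $\Dm^*$, and let $\Rad$ be an independent matrix of i.i.d.\ random signs. By Jensen's inequality and symmetry,
\[
\Ep S\leq\Ep\sup_{\Zm}\Big\{\sum_{i,t}\varepsilon_{it}f_{it}(Z_{it})-\frac\rho2\|\Zm\|_1\Big\},\qquad f_{it}(z)=(D_{it}^{**}-D_{it}^*)z^2 .
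\]
Each $f_{it}$ is Lipschitz with constant $4M$ on $[-2M,2M]$. For any bounded function $h$, averaging over the single sign $\varepsilon_{it}$ gives
\begin{align*}
\Ep\sup_{\Zm}\{h(\Zm)+\varepsilon_{it}f_{it}(Z_{it})\}
&\leq\tfrac12\sup_{\Zm,\Wm}\{h(\Zm)+h(\Wm)+4M|Z_{it}-W_{it}|\}\\
&=\Ep\sup_{\Zm}\{h(\Zm)+4M\varepsilon_{it}Z_{it}\}.
\end{align*}
We apply this to one cell at a time. Since $\|\Zm\|_1\leq2M\sqrt{nNT}\leq2ML^{3/2}$, we obtain
\[
\Ep S\leq\Ep\sup_{\Zm}\Big\{4M\ip{\Rad}{\Zm}-\frac\rho2\|\Zm\|_1\Big\}\leq8M^2L^{3/2}\,\Ep\big(\|\Rad\|_\infty-2C_0\sqrt L\big)_+ .
\]
By \eqref{eq:subg}, the last expectation is at most $C_0e^{-L}$.
\done

\pf{Lemma~\ref{lem:design}}
We first show that (a) holds whenever
\begin{equation}\label{eq:adm}
\delta_j\sqrt{w_j}\leq\bar s_{j+1}\ \text{ for all }j,\qquad\min\Big\{\max_j\delta_j,\Big(\sum_jw_j\delta_j^2\Big)^{1/2}\Big\}\leq1 .
\end{equation}
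The second condition gives $s_1(m)\leq\|m\|_{L_2}\leq1$. The function $m$ is the sum of a function of $A_i$ alone, which has rank at most one, and of $\sum_j\delta_j\ind\{A_i=j\}(b_{tj}-\eta_j)$. In the latter sum both the left and the right factors are orthogonal, so its singular values are the numbers $\delta_j\{q_j\eta_j(1-\eta_j)\}^{1/2}\leq\bar s_{j+1}$. Weyl's inequality gives $s_{j+1}(m)\leq\bar s_{j+1}$.

Write $\bar\tau=\tau_n(\bar s)$, and let $h_n$ be the first term of $r_n(\bar s,M)$. We consider three choices.
\begin{enumerate}[(i)]
\item Take $J=1$, $w_1=1/n$ and $\delta_1=\min\{\sqrt n,M\}$. Then $m$ has rank at most one and $\|m\|_{L_2}\leq1$, so (a) holds. Also $d_n\geq1/n$.
\item If $n\geq2$, take $J=n-1$, $w_j=1/n$ and $\delta_j=\min\{\sqrt n\,\bar s_{j+1},M\}/\kappa$. Then \eqref{eq:adm} holds by the definition of $\kappa\geq1$.
\item If $\bar\tau^2>2n\bar s_n^2$, choose $J$ with $\bar s_{n+J}>0$ and $\tau_*^2:=\sum_{j\leq J}\bar s_{n+j}^2\geq\bar\tau^2/2$. Take $w_j=\bar s_{n+j}^2/\tau_*^2\leq1/n$ and $\delta_j=\min\{\tau_*,M\}/\kappa\leq1$. Then \eqref{eq:adm} holds, and $d_n\geq\min\{\bar\tau,M\}/(\sqrt2\kappa)$.
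\end{enumerate}
Select the available choice with the largest $d_n$. From (i) and (ii) we get $h_n\leq2\kappa d_n$. If (iii) is available, then $\min\{\bar\tau,M\}\leq\sqrt2\kappa d_n$. Otherwise $\min\{\bar\tau,M\}\leq\sqrt2\min\{\sqrt n\,\bar s_n,M\}\leq\sqrt2h_n$. In both cases $r_n(\bar s,M)\leq(2+2\sqrt2)\kappa d_n\leq5\kappa d_n$, which proves (b).
\done

\end{document}
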